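\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[bookmarks=false]{hyperref}

\numberwithin{equation}{section}

\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}{Example}
\newtheorem{df}[thm]{Definition}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\rE}{\mathrm{E}}
\newcommand{\rZ}{\mathrm{Z}}
\newcommand{\Ball}{\mathrm{Ball}}
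\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\II}{{\rm II}}
\newcommand{\III}{{\rm III}}

\begin{document}

\title{Strongly ergodic actions on infinite factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sigma$ be an action of a countably infinite group on a diffuse infinite factor with separable predual, and suppose that the crossed product is a factor. We prove that $\sigma$ has a strongly ergodic cocycle perturbation if and only if it is centrally ergodic. The only exceptions are the trace scaling actions of virtually cyclic groups. In particular, a type $\III$ factor is full if and only if it has an automorphism which is ergodic on the Ocneanu ultrapower. This gives a negative answer to Marrakchi's question of whether amenability of the group rules out strong ergodicity in the absence of an invariant state. We also show that every full infinite factor has a maximal abelian subalgebra which stays maximal abelian in the ultrapower, and that every full $\III_1$ factor has a weight whose ultrapower has trivial centralizer. The main tool is a local quantization theorem which is uniform over the unit ball.
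\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

\subsection*{Introduction}
Let $\sigma : \Gamma \curvearrowright M$ be an action of a group on a factor. Following \cite{Ma18a}, we call $\sigma$ \emph{strongly ergodic} if it acts ergodically on every Ocneanu ultrapower $M^\omega$, and \emph{centrally ergodic} if it acts ergodically on every asymptotic centralizer $M_\omega \subset M^\omega$. Central ergodicity is necessary for the fullness of $M \rtimes_\sigma \Gamma$. It is automatic when $M$ itself is full, and it is not affected when $\sigma$ is replaced by a cocycle perturbation $\sigma^v=\Ad(v) \circ \sigma$. The purpose of this paper is to determine how much more is needed for strong ergodicity.

When there is an invariant state, the amenability of $\Gamma$ is a further obstruction. For probability spaces this is a classical consequence of the Rokhlin lemma. Popa, Shlyakhtenko and Vaes \cite{PSV18} proved it for free trace preserving actions. Marrakchi \cite[Theorem 3.3]{Ma18a} then showed that a state preserving action of an amenable group on an infinite dimensional von Neumann algebra is never strongly ergodic, and used this to solve Jones' problem on the fullness of crossed products by amenable groups. He asked in \cite[Remark 3.7]{Ma18a} whether the invariant state can be dispensed with. The question has content for diffuse algebras, since atomic ones coincide with their ultrapowers.

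Our first main theorem shows that on infinite factors this obstruction disappears altogether. To state it, let $\rZ^1(\sigma)$ be the Polish space of unitary cocycles. A cocycle is \emph{tempered} if it is a limit of cocycles which come from the regular representation (see Section \ref{prelim}). Tempered cocycles form a nonempty closed set $X(\sigma) \subset \rZ^1(\sigma)$, and $X(\sigma)=\rZ^1(\sigma)$ when $\Gamma$ is amenable. We call $\sigma$ \emph{exceptional} if $M$ is of type $\II_\infty$ and the homomorphism $\Gamma \to \R_+^*$ by which $\sigma$ scales the trace has finite kernel and discrete image. This forces $\Gamma$ to be virtually cyclic, and no perturbation of such an action is even ergodic (Remark \ref{exceptional}).

\begin{letterthm} \label{main}
Let $M$ be a diffuse infinite factor with separable predual. Let $\sigma : \Gamma \curvearrowright M$ be a non-exceptional action of a countably infinite group such that $M \rtimes_\sigma \Gamma$ is a factor. The following are equivalent:
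\begin{itemize}
\item [$(\rm i)$] $\sigma$ is centrally ergodic.
\item [$(\rm ii)$] $\sigma^v$ is strongly ergodic for some $v \in \rZ^1(\sigma)$.
\item [$(\rm iii)$] $\sigma^v$ is strongly ergodic for all $v$ in a dense $G_\delta$ subset of $X(\sigma)$.
\end{itemize}
\end{letterthm}

The theorem applies whenever $M$ or $M \rtimes_\sigma \Gamma$ is full. It answers the question above in the negative, already for $\Gamma=\Z$, and it identifies the factors that give counterexamples.

\begin{lettercor} \label{main cor}
Let $M$ be a diffuse factor with separable predual.
\begin{itemize}
\item [$(\rm i)$] $M$ admits a strongly ergodic action of a discrete amenable group if and only if $M$ is full and infinite.
\item [$(\rm ii)$] If $M$ is of type $\III$, then $M$ is full if and only if it has a strongly ergodic automorphism. In that case, for every $\alpha \in \Aut(M)$ of infinite order in $\Out(M)$, the automorphism $\Ad(u) \circ \alpha$ is strongly ergodic for a generic $u \in \cU(M)$.
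\end{itemize}
\end{lettercor}

The closest earlier results concern ergodicity on $M$ itself. Marrakchi and Vaes \cite{MV23} introduced the Baire category approach to this problem and proved that outer actions of infinite amenable groups on $\II_1$ factors have ergodic cocycle perturbations. Isono \cite{Is25} obtained analogs for state preserving actions on $\III_1$ factors, and Houdayer and Marrakchi \cite{HM26} for actions of locally compact abelian groups on $\II_1$ factors. The perturbed actions in these papers preserve a state. The actions of amenable groups given by Theorem \ref{main} cannot do so, and their construction requires estimates which hold uniformly on the unit ball of $M$.

If the crossed product is not a factor, it is still true that the ultrapower creates no new fixed points.

\begin{letterthm} \label{main fixed}
Let $M$ be a diffuse infinite factor with separable predual and let $\sigma : \Gamma \curvearrowright M$ be a centrally ergodic non-exceptional action of a countably infinite group. For all $v$ in a dense $G_\delta$ subset of $X(\sigma)$, we have $(M^\omega)^{\sigma^v}=M^{\sigma^v}$ for every ultrafilter $\omega$.
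\end{letterthm}

\begin{exam}
Let $M$ be a full diffuse infinite factor with separable predual and let $\Z$ act trivially on $M$. Theorem \ref{main fixed} says that a generic unitary $u \in M$ satisfies $\{u\}' \cap M^\omega \subset M$. Thus any maximal abelian subalgebra $A \subset M$ containing $u$ satisfies
$$A' \cap M^\omega=A.$$
Conversely, the existence of such an $A$ forces $M_\omega \subset M$, hence fullness.
\end{exam}

For ICC groups, the same method gives a rigidity statement which is not limited to ultrapowers and needs no assumption on the action. A \emph{$\Gamma$-extension} of $M$ is a von Neumann algebra $N \supset M$ with a faithful normal conditional expectation $\rE : N \to M$ and an action of $\Gamma$ which extends $\sigma$ and commutes with $\rE$.

\begin{letterthm} \label{main icc}
Let $\sigma : \Gamma \curvearrowright M$ be any action of a countably infinite ICC group on a diffuse infinite factor with separable predual. If $\Gamma$ is amenable, suppose that $M$ is not of type $\III_0$. For all $v$ in a dense $G_\delta$ subset of $X(\sigma)$, we have $N^{\sigma^v} \subset M' \cap N$ for every $\Gamma$-extension $N$.
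\end{letterthm}

Theorem \ref{main icc} is in the spirit of Longo's simple injective subfactors \cite{Lo87}, see also \cite[Proposition 2.10]{ILP96}. Indeed, inner actions of locally finite groups with this property, and with them Corollary \ref{main cor}.$(\rm i)$, can also be extracted from Longo's theorem. That route does not reach outer actions or single automorphisms.

Our last theorem deals with continuous groups. Marrakchi and Vaes \cite{MV23} proved that every $\III_1$ factor with separable predual has a faithful normal state with trivial centralizer. The ultrapower of such a state always has a $\II_1$ centralizer \cite[Theorem 4.20 and Proposition 4.24]{AH12}. Weights behave differently.

\begin{letterthm} \label{main flow}
Let $M$ be a full infinite factor with separable predual. Let $\sigma : G \curvearrowright M$ be a continuous outer action of a noncompact second countable locally compact abelian group which preserves a faithful normal state. Then $\sigma^v$ is strongly ergodic for all $v$ in a dense $G_\delta$ subset of $\rZ^1(\sigma)$.

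In particular, a $\III_1$ factor $M$ with separable predual is full if and only if it has a faithful normal semifinite weight $\psi$ such that $(M^\omega)_{\psi^\omega}=\C$ for every ultrafilter $\omega$.
\end{letterthm}

All these results follow from one mechanism. For a cocycle $r$ coming from the regular representation, the fixed point algebra $Q$ of $\sigma^r$ is a copy of the crossed product. Given a partition of unity in $Q$ by projections equivalent to $1$, we perturb $r$ slightly on each piece so that the pieces become disjoint in every extension. Fixed points must then commute with the partition. The main point is that the partition can be chosen so that \emph{every} contraction which commutes with it almost commutes with a given finite subset of $Q$ (Theorem \ref{quantization}). This is a uniform version of Popa's local quantization principle \cite[Theorem A.1.2]{Po92}, in which the partition depends on the element. For other type $\III$ versions of that principle, see \cite[Section 10]{Ma23}. We use Marrakchi's weak relative Dixmier theorem \cite{Ma19}, but not the solution of the bicentralizer problem.

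\tableofcontents

\section{Preliminaries} \label{prelim}

\subsection*{Basic notations}
For a von Neumann algebra $P$, we write $\Ball(P)$, $\cU(P)$ and $\cZ(P)$ for the unit ball, the unitary group and the center. We view the standard form $\rL^2(P)$ as a $P$-$P$-bimodule and write $\xi_\psi \in \rL^2(P)_+$ for the vector representing $\psi \in P_*^+$. Put $\|x\|_\psi=\|x\xi_\psi\|$. When $\psi$ is faithful, we will mostly use the smaller norm
$$ \|x\|_\psi^\flat=\sup_{a \in \Ball(P)} |\langle x \xi_\psi a, \xi_\psi \rangle|,$$
which comes from the symmetric embedding of $P$ into $P_*$. For $z \in P_*$ and $b \in P$, put $bzb^*=z(b^* \cdot b)$. For $\alpha \in \Aut(P)$, put $\alpha(z)=z \circ \alpha^{-1}$. Recall that, by the Wold decomposition, every isometry of $P$ is a strong limit of unitaries of $P$.

An \emph{extension} of a $\sigma$-finite von Neumann algebra $Q$ is a von Neumann algebra $P \supset Q$ with a faithful normal conditional expectation $\rE : P \to Q$. We use $\rE$ to extend normal functionals from $Q$ to $P$, without changing their names, and to embed $\rL^2(Q)$ in $\rL^2(P)$.

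\subsection*{Ultraproducts}
We allow ultrafilters on arbitrary sets. This does not change the definitions of \cite{Ma18a}, because every ultrafilter is the image of a cofinal ultrafilter on a directed set. The results of \cite{AH12} that we quote hold in this generality with the same proofs.

Let $\psi$ be a faithful normal state on $Q$, let $(P_i)_{i \in I}$ be extensions of $Q$ and let $\omega$ be an ultrafilter on $I$. The Ocneanu ultraproduct $\widetilde P=(P_i,\psi)^\omega$ is a quotient of the multiplier algebra $\mathfrak M^\omega \subset \ell^\infty(I,P_i)$. It is an extension of $Q$, with $\rE((x_i)^\omega)=\lim_\omega \rE(x_i)$ in the weak$^*$ topology. Let $\cL$ be the space of bounded families with $\lim_\omega \|x_i\|_\psi=0$. By \cite[Section 3]{AH12}, we have $\ell^\infty(I,P_i)=\mathfrak M^\omega+\cL+\cL^*$, and the quotient map extends to a unital completely positive map
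$$ \Theta : \ell^\infty(I,P_i) \to \widetilde P \qquad \text{with} \qquad \ker \Theta=\cL+\cL^*.$$
This map is the compression from the Groh--Raynaud ultraproduct to its corner $\widetilde P$.

\begin{lem} \label{ultra}
Let $(x_i)$ and $(a_i)$ be bounded families and put $x=\Theta(x_i)$, $a=\Theta(a_i)$.
\begin{itemize}
\item [$(\rm i)$] For $\eta,\zeta \in \rL^2(Q)$, we have $\langle x\eta a,\zeta\rangle=\lim_\omega \langle x_i \eta a_i,\zeta \rangle$. In particular, $\|x\|_\psi^\flat=\lim_\omega \|x_i\|_\psi^\flat$.
\item [$(\rm ii)$] If $c_i \to c$ and $d_i \to d$ $*$-strongly in $\Ball(Q)$, then $\Theta(c_ix_id_i)=cxd$.
\item [$(\rm iii)$] If the automorphisms $\alpha_i \in \Aut(P_i)$ commute with $\rE$ and all have the same restriction to $Q$, they induce an automorphism $\alpha$ of $\widetilde P$ with $\alpha(x)=\Theta(\alpha_i(x_i))$.
\item [$(\rm iv)$] If each $P_i$ is an ultrapower of $Q$, then $\widetilde P$ is isomorphic to an ultrapower of $Q$, as an extension of $Q$ with an action of $\Aut(Q)$.
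\end{itemize}
\end{lem}
\begin{proof}
If $(l_i) \in \cL$, then $\rE(l_i^*l_i) \to 0$ weakly, so $\|l_i\eta\| \to 0$ and $\|\eta l_i^*\| \to 0$ for all $\eta \in \rL^2(Q)$. Hence both sides of the first formula in $(\rm i)$ vanish if $(x_i)$ or $(a_i)$ lies in $\cL+\cL^*$. For multipliers, the formula is the description of the standard form of $\widetilde P$ in \cite[Section 3]{AH12}. The second formula follows because $\Theta$ maps the unit ball onto the unit ball.

The same observation shows that $\cL$ is a $Q$-bimodule which is invariant under $(\alpha_i)$. This gives $(\rm iii)$. It also gives $(\rm ii)$, since $((c_i-c)x_id_i) \in \cL^*$ and $(cx_i(d_i-d)) \in \cL$.

For $(\rm iv)$, write $P_i=Q^{\omega_i}$ with $\omega_i$ an ultrafilter on $J_i$, and define $\omega'$ on $J=\bigsqcup_i J_i$ by $\lim_{\omega'}=\lim_\omega \lim_{\omega_i}$. The maps $\Theta$ give unital completely positive maps from $\ell^\infty(J,Q)$ to $Q^{\omega'}$ and to $\widetilde P$. Both send the unit ball onto the unit ball at every matrix level, and they have the same kernel by $(\rm i)$. They thus induce a unital complete isometry of $Q^{\omega'}$ onto $\widetilde P$, which is the desired isomorphism.
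\end{proof}

\subsection*{Cocycles}
Let $M$ be an infinite factor with separable predual and fix a faithful normal state $\varphi$ on $M$. Let $\sigma : G \curvearrowright M$ be a continuous action of an infinite second countable locally compact group. The space $\rZ^1(\sigma)$ of continuous maps $v : G \to \cU(M)$ with $v_{gh}=v_g\sigma_g(v_h)$ is Polish for the topology of uniform convergence on compact sets. The cocycles $g \mapsto u^*v_g\sigma_g(u)$, with $u \in \cU(M)$, are \emph{cohomologous} to $v$.

We define $G$-extensions as in the introduction. The action on a $G$-extension $N$ is still denoted by $\sigma$ and is \emph{not} required to be continuous. By Lemma \ref{ultra}, the class of all $G$-extensions and the class of all ultrapowers of $M$ are both closed under ultraproducts. For $v,w \in \rZ^1(\sigma)$, put
$$ N(v,w)=\{ x \in N \mid v_g\sigma_g(x)=xw_g \text{ for all } g \in G\}.$$
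Thus $N^v=N(v,v)$ is the fixed point algebra of $\sigma^v$. It is an extension of $M^v$.

Since $M$ is infinite, we can fix a row of isometries in $M$ which defines a unitary $S : \rL^2(M) \otimes \rL^2(G) \to \rL^2(M)$. For $v \in \rZ^1(\sigma)$ and a unitary representation $\kappa$ of $G$ on $\rL^2(G)$, define a cocycle by
$$ (v \boxtimes \kappa)_g=S(v_g \otimes \kappa_g)\sigma_g(S)^*.$$
For every $G$-extension $N$, the isomorphism $\Ad(S) : N \ovt \B(\rL^2(G)) \to N$ carries $\sigma^v \otimes \Ad(\kappa)$ to $\sigma^{v \boxtimes \kappa}$ and $\rE \otimes \id$ to $\rE$.

Let $\lambda$ and $\rho$ be the left and right regular representations. A cocycle is \emph{regular} if it is cohomologous to $1 \boxtimes \rho$. The closure of the set of regular cocycles is the set $X(\sigma)$ of \emph{tempered} cocycles. For a regular cocycle $r$, we get an identification
\begin{equation} \label{dual picture}
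(N,\sigma^r) \cong (N \ovt \B(\rL^2(G)),\sigma \otimes \Ad(\rho)).
\end{equation}
By duality \cite[Chapter X]{Ta03}, it carries $M^r$ onto $M \rtimes_\sigma G$. This algebra is generated by $1 \otimes \lambda(G)$ and by $\pi(M)$, where $\pi(a) \in M \ovt \rL^\infty(G)$ is the function $h \mapsto \sigma_h^{-1}(a)$. When $G$ is discrete, $N^r$ corresponds in the same way to $N \rtimes_\sigma G$.

\begin{lem} \label{amenable}
If $G$ is amenable, then $X(\sigma)=\rZ^1(\sigma)$.
\end{lem}
\begin{proof}
Let $v \in \rZ^1(\sigma)$. The unitary $W \in M \ovt \rL^\infty(G)$ given by $W(h)=v_{h^{-1}}$ satisfies $(v_g \otimes \rho_g)(\sigma_g \otimes \id)(W)=W(1 \otimes \rho_g)$. Hence $r=v \boxtimes \rho$ is regular. For a unit vector $\eta \in \rL^2(G)$, the isometry $w=S(1 \otimes \eta) \in M$ satisfies $\|r_g\sigma_g(w)-wv_g\|=\|\rho_g\eta-\eta\|$. Take $\eta$ almost invariant under a given compact set and take a unitary $u$ strongly close to $w$. Then $\|u^*r_g\sigma_g(u)-v_g\|_\varphi$ is small on that compact set.
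\end{proof}

\section{Uniform local quantization}

In this section, $Q$ is a von Neumann algebra with separable predual and no type $\rm I$ summand, $\psi$ is a faithful normal state on $Q$ and $\xi=\xi_\psi$.

\begin{thm} \label{quantization}
Suppose that $Q$ is properly infinite. Let $F \subset Q$ be finite and let $\varepsilon>0$. There exist isometries $s_1,\dots,s_k \in Q$ with $\sum_i s_is_i^*=1$ and the following property. For every extension $P$ of $Q$ and every $x \in \Ball(P)$ which commutes with the projections $s_is_i^*$, we have
$$ \sum_{y \in F} \|xy-yx\|_\psi^\flat \leq \varepsilon.$$
\end{thm}

We first work in a fixed extension $P$. The algebras $B=Q' \cap P$ and $D=Q \vee B$ are globally invariant under the modular group of $\psi$. Let $\rE_B$ and $\rE_D$ be the $\psi$-preserving expectations onto them, and let $T$ be the $\psi$-preserving expectation of $Q$ onto $\cZ(Q)$. Since $\rE(B)=\cZ(Q) \subset B$, we have $\rE_B|_Q=T$. For $a \in P$ and $\nu \in Q_*^+$, define $z_{a,\nu} \in P_*$ by
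$$ z_{a,\nu}(x)=\langle x\xi_\nu a,\xi_\nu\rangle.$$
Note that $\|z_{a,\nu}\| \leq \|a\|_\nu$ when $\nu$ is a state.

We will use the main theorem of \cite{Ma19}: for any inclusion $Q_0 \subset P_0$ with a faithful normal conditional expectation and any $a \in P_0$, the weak$^*$ closed convex hull of $\{u^*au \mid u \in \cU(Q_0)\}$ meets $Q_0' \cap P_0$.

\begin{lem} \label{random}
Let $a \in \ker \rE_D$, let $f \in Q$ be a nonzero projection and let $\varepsilon>0$. There is a normal state $\nu$ on $Q$ with $\nu(f)=1$ and $\|z_{a,\nu}\| \leq \varepsilon$.
\end{lem}
\begin{proof}
We may assume that $\|a\| \leq 1$. Fix $n \geq 1$. Choose partial isometries $t_1,\dots,t_n \in Q$ with a common initial projection $e \neq 0$ and with orthogonal ranges under $f$. Let $\nu_0$ be a normal state on $Q$ with $\nu_0(e)=1$, and put $a_{ij}=t_i^*at_j \in \ker \rE_D$. We have $(eQe)' \cap ePe=Be \subset D$. Therefore, by \cite{Ma19}, the closed convex hull of the $\cU(eQe)$-conjugates of $a_{ii}$ contains $0$. So there are independent random unitaries $w_i \in eQe$, taking finitely many values, such that
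$$\|\mathbb E (w_i^*a_{ii}w_i)\|_{\nu_0} \leq n^{-1/2}.$$
Let $\epsilon_1,\dots,\epsilon_n$ be uniformly distributed fourth roots of unity, independent of each other and of the $w_i$. Put $w=n^{-1/2}\sum_i \epsilon_it_iw_i$. Then $w^*w=e$ and $ww^* \leq f$. The functions $\overline{\epsilon_i}\epsilon_j$ with $i \neq j$ are orthonormal and have mean zero, so
$$ \mathbb E \|w^*aw\|_{\nu_0}^2=\mathbb E \Big\| \frac1n \sum_i w_i^*a_{ii}w_i \Big\|_{\nu_0}^2+\frac{1}{n^2}\sum_{i \neq j} \mathbb E\|a_{ij}w_j\|_{\nu_0}^2.$$
The first term is at most $2/n$ by independence. The second is at most $1/n$ because $\sum_i a_{ij}^*a_{ij} \leq 1$ for every $j$. Choose a value of $w$ with $\|w^*aw\|_{\nu_0}^2 \leq 3/n$ and put $\nu=w\nu_0w^*$. Then $\xi_\nu=w\xi_{\nu_0}w^*$, hence $z_{a,\nu}(x)=z_{w^*aw,\nu_0}(w^*xw)$. Thus $\|z_{a,\nu}\| \leq (3/n)^{1/2}$.
\end{proof}

\begin{lem} \label{excision}
Let $\chi$ be a character of $\cZ(Q)$, let $F \subset Q$ be finite and let $\delta>0$. There is a nonzero projection $f \in Q$ with $\|fyf-\chi(T(y))f\| \leq \delta$ for all $y \in F$.
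\end{lem}
\begin{proof}
The state $\chi \circ T$ factors through the quotient $A$ of $Q$ by the norm closed ideal generated by $\ker \chi$. By the spectral theorem, every nonzero hereditary subalgebra of $A$ contains a nonzero projection which lifts to a projection of $Q$. The comparison theorem then shows that $A$ is prime. Since every projection of $Q$ can be halved, $A$ is also antiliminal. By Glimm's theorem \cite[11.2.4]{Di77}, $\chi \circ T$ is therefore a weak$^*$ limit of pure states. By \cite[Proposition 2.3]{AAP86}, it can be excised: there is $h \in Q_+$ of norm $1$ with $\|hyh-\chi(T(y))h^2\| \leq \delta/4$ for all $y \in F$. Take $f=1_{[1/2,1]}(h)$.
\end{proof}

A \emph{column} is a finite family $\bb=(b_i)$ in $Q$ with $\sum_i b_i^*b_i=1$. It defines a seminorm on $P_*$ by
$$ \|z\|_\bb=\sum_i \|b_izb_i^*\|=\sup_{x_i \in \Ball(P)} \Big| z\Big(\sum_i b_i^*x_ib_i\Big)\Big| \leq \|z\|.$$

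\begin{prop} \label{pointwise}
If $z \in P_*$ vanishes on $Q' \cap P$, then $\inf_\bb \|z\|_\bb=0$.
\end{prop}
\begin{proof}
Put $\mathcal A=\operatorname{span}((\ker T) B)+\ker \rE_D$. Then $\mathcal A \subset \ker \rE_B$ and $\mathcal A+B$ is weak$^*$ dense in $P$. Hence $\xi \mathcal A^*$ is dense in $\rL^2(P) \ominus \rL^2(B)$. So any $x \in P$ which is annihilated by all the $z_{a,\psi}$ with $a \in \mathcal A$ belongs to $B$. By the Hahn--Banach theorem, it is thus enough to treat $z=z_{a,\psi}$ where
$$ a=a_1+a_2, \qquad a_1=\sum_{j=1}^m y_jc_j, \qquad y_j \in \ker T, \quad c_j \in B, \quad a_2 \in \ker \rE_D.$$

Fix $\varepsilon>0$ and let $\mathcal S$ be the set of normal states $\nu$ on $Q$ with $\|z_{a,\nu}\| \leq \varepsilon$. We claim that $\psi$ is in the norm closed convex hull of $\mathcal S$. Let $y \in Q$ be self-adjoint and let $\delta>0$. Choose a character $\chi$ of $\cZ(Q)$ with $\chi(T(y)) \geq \psi(y)$. Lemma \ref{excision}, applied to $y,y_1,\dots,y_m$, gives a nonzero projection $f \in Q$ with $fyf \geq (\psi(y)-\delta)f$ and $\|fa_1f\| \leq \varepsilon/2$. Lemma \ref{random} gives a state $\nu$ with $\nu(f)=1$ and $\|z_{a_2,\nu}\| \leq \varepsilon/2$. Then $\nu \in \mathcal S$ and $\nu(y) \geq \psi(y)-\delta$. The claim follows from the Hahn--Banach theorem.

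We can now find $\nu_1,\dots,\nu_k \in Q_*^+$ with $\|z_{a,\nu_i}\| \leq \varepsilon \nu_i(1)$, whose sum $\psi'$ is a state so close to $\psi$ that $\|z_{a,\psi}-z_{a,\psi'}\| \leq \varepsilon$. Let $p$ be the support of $\psi'$. Since $\nu_i \leq \psi'$, there is $b_i \in Qp$ with $b_i\xi_{\psi'}=\xi_{\nu_i}$, and we have $\sum_i b_i^*b_i=p$. Adding $b_0=1-p$, we obtain a column $\bb$. As $b_iz_{a,\psi'}b_i^*=z_{a,\nu_i}$ for $i \geq 1$ and $b_0z_{a,\psi'}b_0^*=0$, we get $\|z_{a,\psi}\|_\bb \leq 2\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quantization}]
A \emph{test} $t$ consists of an extension $P$ of $Q$ and a family $(a_y)_{y \in F}$ in $\Ball(P)$. It defines a functional
$$ z_t(x)=\sum_{y \in F} \langle (xy-yx)\xi a_y,\xi\rangle, \qquad x \in P,$$
which vanishes on $Q' \cap P$. For $b \in Q$, we have
\begin{equation} \label{test}
(bz_tb^*)(x)=\sum_{y \in F} \big( \langle x (by\xi) a_y,b\xi\rangle-\langle x(b\xi)a_y,by^*\xi\rangle \big).
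\end{equation}
We claim that there is a single column $\bb$ such that $\|z_t\|_\bb \leq \varepsilon/2$ for all tests $t$.

Suppose not. For a finite set $I$ of columns, consider the set $C \subset \R^I$ of all vectors $(\|z_t\|_\bb)_{\bb \in I}$. It is convex: given two tests, take the direct sum of the two extensions, equipped with a convex combination of the two expectations. If $C$ were disjoint from $(\varepsilon/2,\infty)^I$, there would be a probability vector $(p_\bb)_{\bb \in I}$ with $\sum_\bb p_\bb\|z_t\|_\bb \leq \varepsilon/2$ for all $t$. The concatenation of the families $p_\bb^{1/2}\bb$ would then be a column as in the claim. So there is a test $t_I$ with $\|z_{t_I}\|_\bb>\varepsilon/2$ for all $\bb \in I$.

Take a cofinal ultrafilter $\omega$ on the directed set of all such $I$. Form a test $t$ by taking the ultraproduct of the extensions and applying $\Theta$ to the elements $a_y$. By \eqref{test} and Lemma \ref{ultra}.$(\rm i)$, we have $\|z_t\|_\bb=\lim_\omega \|z_{t_I}\|_\bb \geq \varepsilon/2$ for every column $\bb$. This contradicts Proposition \ref{pointwise} and proves the claim.

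Let $\bb=(b_1,\dots,b_k)$ be as in the claim. Choose isometries $w_i \in Q$ with $\sum_i w_iw_i^*=1$ and a unitary $u \in Q$ strongly close to the isometry $\sum_i w_ib_i$. Put $s_i=u^*w_i$. Then $s_i^*$ is strongly close to $b_i$. By \eqref{test}, we can choose $u$ so that the column $\mathbf c=(s_i^*)$ satisfies $\|z_t\|_{\mathbf c} \leq \varepsilon$ for all tests $t$. If $x \in \Ball(P)$ commutes with the projections $s_is_i^*$, then $x=\sum_i s_i(s_i^*xs_i)s_i^*$, and so $|z_t(x)| \leq \varepsilon$. It remains to take the supremum over the $a_y$.
\end{proof}

\section{Generic cocycles}

We return to an action $\sigma : G \curvearrowright M$ as in Section \ref{prelim} and write $X=X(\sigma)$.

\begin{df}
A continuous action $\alpha$ of $G$ on a von Neumann algebra is \emph{conservative} if there is no nonzero positive element $a$ such that $\int_G \alpha_g(a)\,dg$ is bounded, where $dg$ is a left Haar measure. A cocycle $v$ is \emph{conservative} if $\sigma^v : G \curvearrowright M$ is conservative.
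\end{df}

The next theorem reduces the study of generic fixed points to the computation of a relative commutant of the crossed product.

\begin{thm} \label{transfer}
Let $\cN$ be either the class of all $G$-extensions of $M$ or the class of all ultrapowers of $M$. Let $N \mapsto A(N)$ be one of the three assignments $A(N)=\C$, $A(N)=M$ or $A(N)=M' \cap N$. Suppose that:
\begin{itemize}
\item [$(\rm a)$] $M \rtimes_\sigma G$ has no type $\rm I$ summand.
\item [$(\rm b)$] The conservative tempered cocycles are dense in $X$.
\item [$(\rm c)$] $(M^r)' \cap N^r \subset A(N)$ for all regular cocycles $r$ and all $N \in \cN$.
\end{itemize}
Then $\{ v \in X \mid N^v \subset A(N) \text{ for all } N \in \cN\}$ is a dense $G_\delta$ subset of $X$.
\end{thm}
\begin{proof}
For $x \in N$, put $q(x)=\inf_{m \in A(N)} \|x-m\|_\varphi^\flat$ in the first two cases. In the third case, put $q(x)=\sum_j 2^{-j}\|xy_j-y_jx\|_\varphi^\flat$, where $(y_j)$ is $*$-strongly dense in $\Ball(M)$. In all cases, $q(x)=0$ if and only if $x \in A(N)$. For $A(N)=M$, this is because $\rE$ is a contraction for $\|\cdot\|_\varphi^\flat$. Fix a free ultrafilter $\omega$ on $\N$. By Lemma \ref{ultra}, every bounded sequence $x_n \in N_n$ satisfies
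\begin{equation} \label{usc}
\lim_\omega q(x_n) \leq q(\Theta(x_n)).
\end{equation}
Define
\begin{align*}
d(v)&=\sup \{ q(x) \mid N \in \cN,\ x \in \Ball(N^v)\},\\
\delta(v,w)&=\sup \{ \|x\|_\varphi^\flat \mid N \in \cN,\ x \in N(v,w),\ \|x\| \leq 1\}.
\end{align*}
If $v^n \to v$, $w^n \to w$ and $x_n \in N_n(v^n,w^n)$ is a bounded sequence, then $\Theta(x_n) \in \widetilde N(v,w)$ by Lemma \ref{ultra}, where $\widetilde N \in \cN$ is the ultraproduct of the $N_n$. Hence $d$ and $\delta$ are upper semicontinuous. By Baire's theorem, it is enough to prove that
\begin{equation} \label{goal}
\liminf_{v \to r,\; v \in X} d(v)=0 \qquad \text{for every regular cocycle } r.
\end{equation}

\emph{Step 1: $\delta$ vanishes on a dense $G_\delta$ subset of $X \times X$.} By $(\rm b)$, it suffices to show that $N(r,w)=0$ when $r$ is regular and $w$ is conservative. The compact subsets of $G$ give, through \eqref{dual picture}, projections $e \in M$ which increase to $1$ and for which $\int \sigma_g^r(e)\,dg$ is bounded. For $x \in N(r,w)$, we have
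$$ \sigma_g^w(\rE(x^*ex))=\rE(x^*\sigma_g^r(e)x).$$
The right hand side has a bounded integral, so $\rE(x^*ex)=0$. Hence $x=0$.

\emph{Step 2: forcing commutation with a partition.} Fix a regular cocycle $r$ and put $Q=M^r$. Let $\mathbf s=(s_1,\dots,s_k)$ be isometries in $Q$ with $\sum_i s_is_i^*=1$, and put
$$ d(r,\mathbf s)=\sup\{q(x) \mid N \in \cN,\ x \in \Ball(N^r),\ x \text{ commutes with all } s_is_i^*\}.$$
We show that the left hand side of \eqref{goal} is at most $d(r,\mathbf s)$. To cocycles $c^1,\dots,c^k$, associate the cocycle
$$ v_g=\sum_i s_ic_g^i\sigma_g(s_i)^*.$$
This operation is continuous and it sends $(r,\dots,r)$ to $r$. If $c^i_g=u_i^*r_g\sigma_g(u_i)$, then $v_g=u^*r_g\sigma_g(u)$ with $u=\sum_i s_iu_is_i^*$. So it maps $X^k$ into $X$. Moreover, $s_i^*N^vs_j \subset N(c^i,c^j)$. By Step 1, the tuples with $\delta(c^i,c^j)=0$ for all $i \neq j$ are dense in $X^k$. We thus obtain a sequence $v^n \to r$ in $X$ such that $N^{v^n}$ commutes with all $s_is_i^*$ for every $N \in \cN$. For any choice of $x_n \in \Ball(N_n^{v^n})$, the element $\Theta(x_n)$ lies in $\Ball(\widetilde N^r)$ and commutes with all $s_is_i^*$. By \eqref{usc}, we get $\lim_\omega d(v^n) \leq d(r,\mathbf s)$.

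\emph{Step 3: $\inf_{\mathbf s} d(r,\mathbf s)=0$.} The algebra $Q \cong M \rtimes_\sigma G$ is properly infinite and has no type $\rm I$ summand. Let $(F_n)$ be an increasing sequence of finite sets whose union is weak$^*$ dense in $Q$. Let $\mathbf s^n$ be given by Theorem \ref{quantization} for $\varphi|_Q$, $F_n$ and $1/n$. Take any $N_n \in \cN$ and any $x_n \in \Ball(N_n^r)$ commuting with the range projections of $\mathbf s^n$. For $y \in \bigcup_n F_n$, we have $\|x_ny-yx_n\|_\varphi^\flat \to 0$, the norm being computed in the extension $N_n^r$ of $Q$. By Lemma \ref{ultra}.$(\rm i)$, the sequence $(x_ny-yx_n)$ lies in the space $\cL+\cL^*$ of the family $(N_n^r)$, hence in that of the family $(N_n)$. Therefore $\Theta(x_n) \in Q' \cap \widetilde N^r \subset A(\widetilde N)$, and \eqref{usc} gives $\lim_\omega q(x_n)=0$. This shows that $\lim_\omega d(r,\mathbf s^n)=0$, and \eqref{goal} follows.
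\end{proof}

We now verify condition $(\rm b)$ for a countably infinite group $\Gamma$. Let $(c(M),\tau,\theta)$ be the core of $M$ with its trace and its trace scaling flow, and put $Z=\cZ(c(M))$. The flow $\theta$ is ergodic on $Z$. The action $\sigma$ induces an action of $\Gamma$ on $Z$, its Connes--Takesaki \emph{module}, which commutes with $\theta$ and is unchanged by cocycle perturbations.

For $\psi \in M_*^+$, let $h_\psi$ be the density of the dual weight with respect to $\tau$, and define $\widehat\psi \in Z_*^+$ by $\widehat\psi(z)=\tau(z1_{(1,\infty)}(h_\psi))$. The map $\psi \mapsto \widehat\psi$ preserves the total mass, is $\Gamma$-equivariant and is additive on functionals with orthogonal supports. It is unchanged when $\psi$ is conjugated by a partial isometry whose initial projection dominates the support of $\psi$. For a diffuse infinite factor, the main theorem of Haagerup and St\o rmer \cite{HS90} states that
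$$ \inf_{u \in \cU(M)} \|u\psi u^*-\psi'\|=\|\widehat\psi-\widehat{\psi'}\|,$$
and that the range of $\psi \mapsto \widehat\psi$ is the cone
$$\mathcal C=\{\chi \in Z_*^+ \mid \chi \circ \theta_s \geq e^{-s}\chi \text{ for all } s \geq 0\}.$$

\begin{prop} \label{conservative}
Let $\sigma : \Gamma \curvearrowright M$ be an action of a countably infinite group on a diffuse infinite factor with separable predual. If the module $\Gamma \curvearrowright Z$ is conservative, then the conservative tempered cocycles are dense in $X$.
\end{prop}
\begin{proof}
Put
$$\gamma(v)=\sup \Big\{ \varphi(a) \;\Big|\; a \in M_+,\ \sum_{g} \sigma_g^v(a) \leq 1\Big\}.$$
Then $v$ is conservative if and only if $\gamma(v)=0$. By weak$^*$ compactness of $\Ball(M)$, the function $\gamma$ is upper semicontinuous. So it is enough to approximate each regular cocycle $r$ by regular cocycles on which $\gamma$ tends to $0$. Put $\alpha=\sigma^r$. By \eqref{dual picture}, there is an infinite projection $e \in M$ with $\sum_g \alpha_g(e)=1$. Let $\psi$ be a normal state with support $e$. Fix $m \geq 1$ and a finite set $F \subset \Gamma$ containing $1$. Call an $m$-tuple $(g_i)$ in $\Gamma$ \emph{separated} if the sets $Fg_i$ are pairwise disjoint.

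Consider the map $K\mu=\int_0^\infty e^{-t}\mu \circ \theta_{-t}\,dt$. It sends $Z_*^+$ into $\mathcal C$, preserves the total mass and commutes with $\Gamma$. For $s>0$, the functional $\mu_s=(1-e^{-s})^{-1}(\widehat\psi-e^{-s}\widehat\psi \circ \theta_{-s})$ is a state, and
$$K\mu_s=(1-e^{-s})^{-1}\int_0^s e^{-t}\widehat\psi \circ \theta_{-t}\,dt \longrightarrow \widehat\psi \qquad \text{as } s \to 0.$$
Choose a state $\mu \in Z_*$ with $\|K\mu-\widehat\psi\|<1/m$.

We claim that $\mu$ is a countable sum
\begin{equation} \label{tiling}
\mu=\sum_{j \geq 1}\sum_{i=1}^m g_{j,i} \cdot \nu_j,
\end{equation}
where $\nu_j \in Z_*^+$ and each tuple $(g_{j,i})_i$ is separated. Write $Z=\rL^\infty(Y)$, and let $\mu' \in Z_*^+$ be nonzero with support $Y' \subset Y$. By conservativity, almost every $y \in Y'$ satisfies $gy \in Y'$ for infinitely many $g$. So there is a separated tuple $(g_i)$ such that $\bigcap_i g_i^{-1}Y'$ has positive measure. Then $\nu=\frac1m \bigwedge_i g_i^{-1} \cdot \mu'$ is nonzero and $\sum_i g_i \cdot \nu \leq \mu'$. The claim follows by exhaustion. Note that $\sum_j \nu_j(1)=1/m$.

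Write $e=\sum_{j \geq 0} e_j$ with all the projections $e_j$ infinite. By \cite{HS90}, for each $j \geq 1$ there is $\psi_j \in M_*^+$, supported under $e_j$, with $\widehat{\psi_j}=K\nu_j$. Put
$$ \psi'=\sum_{j \geq 1}\sum_{i=1}^m \alpha_{g_{j,i}}(\psi_j), \qquad f=\sum_{j \geq 1}\sum_{i=1}^m \alpha_{g_{j,i}}(e_j).$$
These are orthogonal sums, so $\widehat{\psi'}=K\mu$ by \eqref{tiling}. The projections $e$ and $f$ are both equivalent to $1$. By \cite{HS90} again, there is $w \in M$ with $w^*w=e$, $ww^*=f$ and $\|w\psi w^*-\psi'\|<1/m$. By separation, the projections $\alpha_h(f)$ with $h \in F$ are pairwise orthogonal, and they are orthogonal to $e_0$. Hence $\sum_{h \in F}\alpha_h(w)$ is a partial isometry whose initial and final projections have infinite complements. Extend it to a unitary $u$, and consider the regular cocycle
$$v_g=u^*r_g\sigma_g(u)=u^*\alpha_g(u)r_g.$$
By construction,
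\begin{equation} \label{close}
u^*\alpha_g(u)\alpha_h(e)=\alpha_h(e) \qquad \text{whenever } h,\ g^{-1}h \in F.
\end{equation}
Suppose that $x \geq 0$ and $\sum_g \sigma_g^v(x) \leq 1$. Then $a=uxu^*$ satisfies $\sum_g \alpha_g(a) \leq 1$. For $h \in F$, we get
\begin{equation} \label{small}
\alpha_h(\psi)(x)=\alpha_h(w\psi w^*)(a) \leq \frac1m+\sum_{j \geq 1} \psi_j\Big(\sum_{i=1}^m \alpha_{hg_{j,i}}^{-1}(a)\Big) \leq \frac2m.
\end{equation}
Now let $m \to \infty$ and let $F$ increase to $\Gamma$. By \eqref{close}, we have $v \to r$. The supports of the states $\alpha_h(\psi)$ add up to $1$, so \eqref{small} forces any corresponding sequence of elements $x$ to tend weakly to $0$. Hence $\gamma(v) \to 0$.
\end{proof}

\begin{lem} \label{module}
In the setting of Proposition \ref{conservative}, suppose that the module is not conservative. Then $\Gamma$ is amenable, and either $M$ is of type $\III_0$ or $\sigma$ is exceptional.
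\end{lem}
\begin{proof}
Take a nonzero $a \in Z_+$ with $\sum_g g \cdot a \leq 1$. Replacing $a$ by $\sum_n 2^{-n}\theta_{t_n}(a)$, where $(t_n)$ is dense in $\R$, we may assume that $a$ has full support. Dividing by $\sum_g g \cdot a$, we may assume that this sum is $1$. We obtain a unital positive equivariant map $\ell^\infty(\Gamma) \to Z$. Averaging $\theta$ against an invariant mean on $\R$ gives a $\Gamma$-invariant state $Z \to Z^\theta=\C$. Thus $\Gamma$ is amenable.

If $M$ were of type $\III_\lambda$ with $0<\lambda \leq 1$, the unique $\theta$-invariant normal state on $Z$ would be $\Gamma$-invariant. This is impossible since $\Gamma$ is infinite and $\sum_g g \cdot a=1$. If $M$ is of type $\II_\infty$, then $\Gamma$ acts on $Z=\rL^\infty(\R)$ by translations, given by the logarithms of the scaling factors. If $\sigma$ were not exceptional, there would be distinct elements $g_n$ with $g_n \cdot a \to a$ weakly, which is again impossible.
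\end{proof}

\section{Proof of Theorems \ref{main}, \ref{main fixed} and \ref{main icc}}

It remains to check condition $(\rm c)$ of Theorem \ref{transfer}.

\begin{lem} \label{central}
Let $\sigma : \Gamma \curvearrowright M$ be centrally ergodic. Then $(M' \cap N)^\Gamma=\C$ for every ultrapower $N$ of $M$.
\end{lem}
\begin{proof}
Put $A=(M' \cap N)^\Gamma$. The restriction to $M' \cap N$ of the modular group of $\varphi$ does not depend on the choice of $\varphi \in M_*$, so it commutes with $\Gamma$. Hence $A$ is the range of a $\varphi$-preserving expectation. Let $\omega$ be a free ultrafilter on $\N$. By Lemma \ref{ultra}.$(\rm iv)$, we have $A^\omega \subset N^\omega=M^{\omega'}$ for some $\omega'$. The centralizer of $\varphi$ in $M' \cap M^{\omega'}$ is $M_{\omega'}$ by \cite[Proposition 4.35]{AH12}. So the centralizer of $\varphi$ in $A^\omega$ is contained in $(M_{\omega'})^\Gamma=\C$. By \cite[Lemma 3.6]{Ma18a}, $A$ is finite dimensional. As it has a faithful state with trivial centralizer, $A=\C$.
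\end{proof}

\begin{prop} \label{commutant}
Let $N$ be a $\Gamma$-extension of $M$ and put $R=(M \rtimes_\sigma \Gamma)' \cap (N \rtimes_\sigma \Gamma)$.
\begin{itemize}
\item [$(\rm i)$] If $\Gamma$ is ICC, then $R=(M' \cap N)^\Gamma$.
\item [$(\rm ii)$] If $\sigma$ is centrally ergodic and $N=M^\omega$, then $R=\cZ(M \rtimes_\sigma \Gamma)$.
\end{itemize}
\end{prop}
\begin{proof}
Let $x=\sum_g x_gu_g \in R$. Then
\begin{equation} \label{fourier}
ax_g=x_g\sigma_g(a) \quad \text{and} \quad \sigma_h(x_g)=x_{hgh^{-1}} \qquad (a \in M,\ g,h \in \Gamma).
\end{equation}
So $g \mapsto \rE(x_gx_g^*)$ is a summable scalar function which is constant on conjugacy classes. Hence $x_g=0$ unless the class of $g$ is finite. This proves $(\rm i)$.

For $(\rm ii)$, subtract from $x$ its expectation onto $M \rtimes_\sigma \Gamma$. We may then assume that $\rE(x_g)=0$ for all $g$, and we must show that $x=0$. The algebra $N^\omega$ is an ultrapower of $M$. Besides the constant copy of $N$, it contains the copy $j(N)=M^\omega \subset N^\omega$ induced by the inclusion $M \subset N$. The embedding $j$ is equivariant and it is the identity on $M$. The canonical expectation $\rE_N : N^\omega \to N$ satisfies $\rE_N \circ j=\rE$.

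Let $C$ be a finite conjugacy class and put $c=\sum_{g \in C} x_gj(x_g)^*$. By \eqref{fourier}, $c$ commutes with $M$ and is $\Gamma$-invariant. So $c$ is a scalar by Lemma \ref{central}. Since $\rE_N(c)=0$, we get $c=0$. For $h \in C$, it follows that
$$ 0=\rE\big(x_h^*\rE_N(cj(x_h))\big)=\sum_{g \in C} \rE(x_h^*x_g)\rE(x_h^*x_g)^*.$$
The term $g=h$ gives $x_h=0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main}, \ref{main fixed} and \ref{main icc}]
Condition $(\rm a)$ of Theorem \ref{transfer} holds in all three cases. Indeed, every nonzero direct summand of $M \rtimes_\sigma \Gamma$ admits a normal conditional expectation onto a copy of $M$, and the range of a normal conditional expectation on a type $\rm I$ algebra is of type $\rm I$ \cite{To59}.

Suppose that $\sigma$ is centrally ergodic and not exceptional. If $\Gamma$ is amenable, then $M$ is full by \cite[Remark 3.7]{Ma18a}, hence not of type $\III_0$ by \cite{Co74}. So in every case the module is conservative by Lemma \ref{module}, and condition $(\rm b)$ holds by Proposition \ref{conservative}. By Proposition \ref{commutant}.$(\rm ii)$, condition $(\rm c)$ holds for the class of ultrapowers with $A(N)=M$. This proves Theorem \ref{main fixed}.

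If moreover $M \rtimes_\sigma \Gamma$ is a factor, then $(\rm c)$ holds with $A(N)=\C$. This proves $(\rm i) \Rightarrow (\rm iii)$ in Theorem \ref{main}. The implication $(\rm iii) \Rightarrow (\rm ii)$ is trivial, and $(\rm ii) \Rightarrow (\rm i)$ holds because $\sigma$ and $\sigma^v$ agree on $M_\omega$.

Finally, an action of an infinite ICC group is never exceptional. So under the assumptions of Theorem \ref{main icc}, condition $(\rm b)$ holds by Lemma \ref{module} and Proposition \ref{conservative}. In the picture \eqref{dual picture}, the subalgebra $(M' \cap N)^\Gamma$ of $N \rtimes_\sigma \Gamma$ is $(M' \cap N)^\Gamma \otimes 1$, and it commutes with $M \ovt \B(\ell^2(\Gamma))$. By Proposition \ref{commutant}.$(\rm i)$, condition $(\rm c)$ thus holds for the class of all $\Gamma$-extensions with $A(N)=M' \cap N$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main cor}]
If an amenable group acts strongly ergodically on $M$, then $M$ is full by \cite[Remark 3.7]{Ma18a} and it is not of type $\II_1$ by \cite[Theorem 3.3]{Ma18a}. Conversely, if $M$ is full and infinite, apply Theorem \ref{main} to the trivial action of a countably infinite amenable ICC group. This proves $(\rm i)$.

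Let $M$ be full of type $\III$. The last assertion of $(\rm ii)$ is Theorem \ref{main} for $\Gamma=\Z$, combined with Lemma \ref{amenable}. It remains to find an automorphism of infinite order in $\Out(M)$. The kernel of the modular homomorphism $\R \to \Out(M)$ is closed because $M$ is full, and proper because $M$ is of type $\III$. So it is countable, and all but countably many modular automorphisms will do.
\end{proof}

\begin{rem} \label{exceptional}
Exceptional actions must be excluded from Theorem \ref{main}. They are stable under cocycle perturbation and they are never ergodic. Indeed, let $g$ generate a normal infinite cyclic subgroup of finite index, chosen so that $\sigma_g$ contracts the trace. For a nonzero finite projection $p$, the projection $q=\bigvee_{n \geq 0} \sigma_g^n(p)$ is finite. So $e=q-\sigma_g(q)$ is nonzero, and its translates under the powers of $\sigma_g$ are pairwise orthogonal. The map $x \mapsto \sum_{n \in \Z}\sigma_g^n(x)$ embeds $eMe$ into the fixed point algebra of $\sigma_g$. The finite group $\Gamma/\langle g \rangle$ cannot act ergodically on this infinite dimensional algebra.
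\end{rem}

\section{Proof of Theorem \ref{main flow}}

Let $\sigma : G \curvearrowright M$ be as in Theorem \ref{main flow}. We take $\varphi$ to be $\sigma$-invariant and put $\xi=\xi_\varphi$. We will use two results on full factors. By \cite{Ma18b}, the $\rm C^*$-algebra generated by the left and right actions of $M$ on $\rL^2(M)$ contains the compact operators. By \cite{MV21}, outer actions on $M$ are strictly outer, that is, $\pi(M)' \cap (M \rtimes_\sigma G)=\C$. The latter implies that
\begin{equation} \label{strict}
\pi(M)' \cap (M \ovt \B(\rL^2(G)))=1 \otimes \rL^\infty(G).
\end{equation}
Indeed, the left hand side is globally invariant under $\sigma \otimes \Ad(\rho)$ and contains the characters of $G$ as eigenunitaries. By Landstad's theorem \cite[Chapter X]{Ta03}, it is generated by these characters and by its fixed points, which are scalars.

\begin{prop} \label{commutant flow}
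For every ultrapower $N$ of $M$ and every regular cocycle $r$, we have $(M^r)' \cap N^r=\C$.
\end{prop}
\begin{proof}
We work in the picture \eqref{dual picture}. Let $x \in (M^r)' \cap N^r$. Then $(\rE \otimes \id)(x)$ is central in $M \rtimes_\sigma G$, hence scalar. So we may suppose that $(\rE \otimes \id)(x)=0$. Assume for a contradiction that $x \neq 0$. Since $G$ is abelian, $x$ commutes with $1 \otimes \rho(G)=1 \otimes \lambda(G)$. Therefore $x$ is fixed by $\sigma \otimes \id$.

By a covering argument, there are $g,h \in G$ such that
$$y=(1 \otimes 1_U)x(1 \otimes 1_V) \neq 0$$
for all compact neighborhoods $U$ of $h$ and $V$ of $g$. The operator $y$ commutes with $\pi(M)$. By \eqref{strict}, we have $(\rE \otimes \id)(y^*y)=1 \otimes k$ for a nonzero function $k \geq 0$ supported in $V$. Rescale $y$ so that $\int k=1$, and put $\eta=y(\xi \otimes 1_V)$. This is a unit vector in $H \otimes \rL^2(U)$, where $H=\rL^2(N) \ominus \rL^2(M)$. For $a,b \in M$, we have
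$$ \langle \pi(a)\eta b,\eta\rangle=\int_V k(s)\langle \sigma_s^{-1}(a)\xi b,\xi\rangle\,ds.$$
Let $M_c \subset M$ be the $\rm C^*$-algebra of elements on which $\sigma$ is norm continuous, and put $\alpha=\sigma_{g^{-1}h}$. As $U$ and $V$ shrink to $h$ and $g$, we obtain
\begin{equation} \label{coefficient}
\langle (a \otimes 1)\eta b,\eta\rangle \longrightarrow \langle \alpha(a)\xi b,\xi\rangle
\end{equation}
for all $a \in M_c$ and $b \in M$.

The normal states $a \mapsto \langle (a \otimes 1)\eta,\eta\rangle$ on $M$ are $\sigma$-invariant, because $y$ is fixed by $\sigma \otimes \id$. They thus take the same value at $a \in M$ and at $\int f(s)\sigma_s(a)\,ds \in M_c$, for any probability density $f$. By \eqref{coefficient}, they converge to $\varphi$ pointwise on all of $M$. In particular, $\|(a \otimes 1)\eta\| \to \|a\|_\varphi$ for every $a \in M$. Since $M_c$ is $\|\cdot\|_\varphi$-dense, \eqref{coefficient} holds for all $a,b \in M$.

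For $t \in M \odot M^{\rm op}$, write $\|t\|$ and $\|t\|_{\rm ess}$ for its norm and its essential norm on $\rL^2(M)$, and $\|t\|_H$ for its norm on $H$. Since $\xi$ is cyclic, \eqref{coefficient} gives $\|(\alpha \otimes \id)(t)\| \leq \|t\|_H$. The bimodule $H$ sits in the Hilbert space ultrapower of $\rL^2(M)$ and is orthogonal to the constant vectors, so compact operators vanish on it. Hence
$$ \|(\alpha \otimes \id)(t)\| \leq \|t\|_H \leq \|t\|_{\rm ess} \leq \|t\|.$$
Conjugating by the modular conjugation, we also get $\|(\id \otimes \alpha)(t)\| \leq \|t\|$ for all $t$. Therefore
$$ \|t\|=\|(\alpha \otimes \alpha)(t)\| \leq \|(\alpha \otimes \id)(t)\| \leq \|t\|_{\rm ess}.$$
So the $\rm C^*$-algebra generated by $M \odot M^{\rm op}$ on $\rL^2(M)$ contains no nonzero compact operator. This contradicts \cite{Ma18b}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main flow}]
We apply Theorem \ref{transfer} to the class of ultrapowers with $A(N)=\C$. The factor $M \rtimes_\sigma G$ contains $M$ as an irreducible subfactor, and $M$ is not of type $\rm I$ since it has outer automorphisms. This gives $(\rm a)$. Condition $(\rm c)$ is Proposition \ref{commutant flow}.

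For $(\rm b)$, identify $\rL^2(G)$ with $\rL^2(\widehat G)$ and approximate the identity map of $\widehat G$ by countably valued Borel maps. This shows that $\rho$ is a strong limit, uniformly on compact sets, of representations $\kappa$ which are direct sums of characters. For such a $\kappa$, the action $\sigma \otimes \Ad(\kappa)$ preserves a faithful normal state. It is conservative because $G$ is not compact. So every regular cocycle is a limit of conservative cocycles, and these are tempered by Lemma \ref{amenable}. This proves the first assertion.

Now let $M$ be a full $\III_1$ factor. The modular flow $\sigma^\varphi$ is outer, so it has a strongly ergodic cocycle perturbation. By Connes' converse Radon--Nikodym theorem \cite{Co72}, the cocycle equals $(D\psi : D\varphi)$ for a faithful normal semifinite weight $\psi$. The modular flow of $\psi^\omega=\psi \circ \rE$ is the ultrapower of $\sigma^\psi$ by \cite[Section 4]{AH12}. Hence $(M^\omega)_{\psi^\omega}=\C$. Conversely, $M_\omega \subset (M^\omega)_{\psi^\omega}$ for every $\psi$, so the existence of such a weight implies that $M$ is full.
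\end{proof}

\end{document}
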